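\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
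\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{On Lehmer's problem for abelian varieties over complex function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50, 14K15, 11F50}
\keywords{Lehmer's problem, N\'eron--Tate height, Betti map, monodromy, Jacobi forms}

\begin{abstract}
Let $A$ be an abelian variety over the function field $K$ of a complex curve. We prove Lehmer's inequality $\hh(P)\geq c/[K(P):K]$ for every point of positive height whose field of definition has no branch point extremely close to, but distinct from, a place of bad reduction. This settles Lehmer's problem over the maximal extension of $K$ unramified outside any finite set, with no hypothesis on the dimension, reduction or monodromy of $A$. If $A$ is geometrically simple of dimension at least two and degenerates somewhere, we gain a power of the degree.
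\end{abstract}

\maketitle

\section{Introduction}

Lehmer asked whether the height of an algebraic number of degree $D$ is either zero or at least $c/D$. The same question can be asked on abelian varieties; see David--Hindry \cite{DH00} for the conjectures over number fields. We study it over function fields.

Let $B$ be a smooth projective complex curve, let $K=\CC(B)$, and let $A$ be an abelian variety of dimension $g$ over $K$. Let $\hh$ be the N\'eron--Tate height on $A(\overline K)$ attached to a symmetric ample line bundle. Lehmer's problem is to find $c>0$ such that
\begin{equation}\label{eq:Lehmer}
\hh(P)=0\quad\text{or}\quad \hh(P)\geq \frac{c}{D}
\end{equation}
whenever $P\in A(L)$ and $[L:K]=D$. Let $\Sigma\subset B$ be the set of places at which $A$ does not have potentially good reduction. If $\Sigma$ is empty, then the numbers $D\hh(P)$ have bounded denominators and \eqref{eq:Lehmer} is immediate. The difficulty comes from extensions that are highly ramified over $\Sigma$.

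For non-isotrivial elliptic curves, Silverman \cite{Sil24} stated \eqref{eq:Lehmer} as a conjecture and proved an explicit bound $c/D^2$, using the method of \cite{HS90}. In higher dimension, Looper--Silverman \cite{LS24} obtained a conditional bound of exponent $2$ for abelian surfaces. Looper \cite{Loo24} then proved the bound $cD^{-2g-3}(\log D)^{-2g}$, which is the best general bound we know of in the literature. Recently, Looper--Yap \cite{LY26} proved the Lang--Silverman conjecture over complex function fields, with a constant depending on the gonality of the base.

We reach the exponent $1$ for all abelian varieties, under a condition on the position of the branch points. Fix a local coordinate $q$ at each point of $\Sigma$. We say that an extension $L/K$ of degree $D$ satisfies $(\mathrm R_\eps)$ if it has no branch point in the \emph{punctured} discs
$$
0<|q|<\exp(-D^{\eps}).
$$
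The ramification over $\Sigma$ itself, and everywhere outside these discs, is arbitrary.

\begin{theorem}[see Section \ref{sec:Lehmer}]\label{MTH1}
For every abelian variety $A$ over $K$, there are $c,\eps>0$ such that \eqref{eq:Lehmer} holds for all finite extensions $L/K$ satisfying $(\mathrm R_\eps)$ and all $P\in A(L)$.
\end{theorem}

For a finite set $S\subset B$, let $K_S$ be the maximal extension of $K$ unramified outside $S$. If $S$ contains the places of bad reduction, then $A(K_S)$ contains all torsion points and is divisible.

\begin{corollary}\label{COR}
For every $A$ and every finite set $S$, there is $c>0$ such that each $P\in A(K_S)$ satisfies $\hh(P)=0$ or $\hh(P)\geq c/[K(P):K]$.
\end{corollary}

The exponent is optimal, as one sees by dividing a non-torsion point of an elliptic curve by large integers. It can be improved when the following two kinds of factors are absent.

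\begin{theorem}[see Theorem \ref{th:saving} and Section \ref{sec:Lehmer}]\label{MTH2}
Suppose that no simple factor of $A_{\overline K}$ is an elliptic curve or has potentially good reduction everywhere. Then there are $c,\eps>0$ such that
$$
\hh(P)\geq cD^{-1+\eps}
$$
for all extensions $L/K$ of degree $D$ satisfying $(\mathrm R_\eps)$ and all non-torsion $P\in A(L)$.
\end{theorem}

We do not prove \eqref{eq:Lehmer} for all extensions. Remark \ref{rem:limit} explains where $(\mathrm R_\eps)$ is needed.

As in the work on the geometric Bogomolov conjecture \cite{GH19,CGHX21}, we use Betti coordinates and monodromy. If $D\hh(P)$ is small, the conjugates of $P$ form a set of at most $D$ points in a real torus, which is invariant under monodromy up to errors of size about $D^{-1/2}$. We show that such a set must concentrate near a well separated invariant set of torsion points, and that the ampleness of the Hodge bundle forbids this. The first statement resembles the theorem of Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM11}, but we need the precise threshold $D^{-1/2}$ for monodromy groups that may be thin. We obtain it from the inertia groups over $\Sigma$. They arrange the conjugates along cosets of cyclic groups, to which we apply the bush and $L^2$ arguments developed for the Kakeya problem \cite{Bou91,Cor77}.

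Section \ref{sec:monodromy} collects facts on monodromy and torsion points. In Section \ref{sec:cusp}, we describe the conjugates near a degenerate fibre and show that they avoid torsion points. In Section \ref{sec:rigidity}, we treat simple abelian varieties of dimension at least two. In Section \ref{sec:Lehmer}, we treat elliptic factors by means of Jacobi forms and deduce the results above.

\section{Monodromy and torsion points}\label{sec:monodromy}

In Sections \ref{sec:monodromy}--\ref{sec:rigidity}, we assume that $A$ is geometrically simple, principally polarized and semistable, that $g\geq 2$, and that $\Sigma\neq\emptyset$. Let $V\simeq\ZZ^n$, $n=2g$, be the first homology group of a fibre and put $T=V_\RR/V$. We write $|\cdot|$ for the Euclidean norm and for the distance to $0$ in a torus. Let $\Gamma\subset\mathrm{Sp}(V)$ be the monodromy group. We also assume that its Zariski closure $G$ is connected.

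Fix a point of $\Sigma$ and a generator $1+N$ of the local monodromy there. Then $N^2=0$, and $W=NV_\QQ$ has dimension $r$ with $1\leq r\leq g$. Let $\fg$ be the $\QQ$-span of the $\Gamma$-conjugates of $N$. For conjugates $N_a,N_{a'}$ of $N$ with images $W_a,W_{a'}$, put
$$
U_{aa'}=W_a\quad\text{if } r=g,\qquad U_{aa'}=W_a+W_{a'}\quad\text{if } r<g.
$$
This subspace has codimension at least two.

\begin{lemma}\label{lem:monodromy}
The following statements hold.
\begin{enumerate}
\item We have $\fg=\Lie G$, and $V_\QQ$ is an irreducible $\fg$-module.
\item The Hodge bundle of $A$ is ample on $B$.
\item For $0\neq v\in W_a$, there are $G(\CC)$-conjugates $N_{a'},N_b$ of $N$ with $W_a\cap W_{a'}=0$ and $N_bv\notin U_{aa'}$.
\item For $0\neq v\in V_\QQ$, we have $\dim\fg v\geq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Deligne \cite{Del71,Del87}, $G$ is semisimple and $V_\CC=\bigoplus E_k\otimes M_k$, where the $E_k$ are distinct irreducible local systems carrying polarized complex variations of Hodge structure, and the $M_k$ are constant. The isotypic components of $V_\QQ$ are subvariations, so there is only one. Hence the $E_k$ are Galois conjugate, and $N\neq0$ on each of them. In particular, no $E_k$ is unitary. Thus each $E_k$ has two Hodge types and each $M_k$ has one. It follows that $\End_\Gamma(V_\QQ)$ has type $(0,0)$ and equals the division algebra $\End(A)\otimes\QQ$. So $V_\QQ$ is irreducible under $\Gamma$.

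Write $\Lie G=\fg\oplus\fg'$ as a sum of ideals. It is a subvariation of $\End V_\QQ$ \cite{And92}, and its Hodge grading at a point is given by an element $\mu+\mu'\in\fg_\CC\oplus\fg'_\CC$. Every simple factor of $\fg_\RR$ contains a non-zero nilpotent element and is therefore non-compact, so $\mu$ is non-zero in every simple factor of $\fg_\CC$. Each $E_k$ is the tensor product of a non-trivial $\fg_\CC$-module and a $\fg'_\CC$-module, and $\mu+\mu'$ has only two eigenvalues on it. This forces $\mu'=0$. Then $\Gamma$ preserves a lattice and a definite form in $\fg'$, so it acts on $\fg'$ through a finite group. Hence $\fg'=0$.

(2) By Fujita's decomposition \cite{CD17}, the Hodge bundle is the sum of an ample bundle and a flat bundle coming from a unitary local subsystem of $V_\CC^\vee$. We have just seen that the latter is zero.

(3) We may take $N_a=N$. Complete $N$ to an $\mathfrak{sl}_2$-triple in $\fg$, with opposite nilpotent element $N^-$. This gives gradings $V_\QQ=V_1\oplus V_0\oplus V_{-1}$ and $\fg=\bigoplus_{|k|\leq2}\fg_k$, with $V_1=W$. Take $N_{a'}=N^-$, whose image is $V_{-1}$. If $r=g$, take $N_b=N^-$ as well. If $r<g$, put $V'=\{v\in V_1:\fg_{-1}v=0\}$. Then $V'+\fg_{-2}V'$ is a proper submodule of $V_\QQ$, so $V'=0$. Thus $\fg v\not\subset V_1+V_{-1}$, which gives $N_b$.

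(4) After translating $v$ by $\Gamma$, we may assume that its components $v_{\pm1}$ are non-zero. Then $\fg v$ contains the non-zero spaces $\fg_2v_{-1}\subset V_1$ and $\fg_{-2}v_1\subset V_{-1}$.

If $r<g$, the projection of $\fg v$ to $V_0$ contains $\fg_1v_{-1}$, which is non-zero by the argument for (3). In the limit mixed Hodge structure \cite{Sch73}, the class of $v_{-1}$ has type $(0,0)$, and $\fg_1$ and $V_0$ represent the graded pieces of weight $-1$. So $\fg_1v_{-1}$ is a Hodge structure of odd weight, and its dimension is at least two.

If $r=g$, then $\fg=\fg_2+[\fg_2,\fg_{-2}]+\fg_{-2}$, since the right-hand side is an ideal containing $N$. Suppose that $\fg_2v_{-1}=\QQ Nv_{-1}$. The Weyl element gives $\fg_{-2}Nv_{-1}=\QQ v_{-1}$, so $v_{-1}$ and $Nv_{-1}$ span a submodule. This is impossible as $n\geq4$. Thus $\dim\fg_2v_{-1}\geq2$, and likewise $\dim\fg_{-2}v_1\geq2$.
\end{proof}

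We measure torsion points in two ways. For $0\neq\chi\in V^\vee$ and a torsion point $t\in T$, put
$$
M_\chi=\{t'\in T:\chi(\gamma t')=0\text{ for all }\gamma\in\Gamma\},\qquad \|t\|=\#\big((\fg\cap\End V)\,t\big).
$$
Both $M_\chi$ and $\|\cdot\|$ are $\Gamma$-invariant.

\begin{lemma}\label{lem:separation}
Let $t\neq t'$ be torsion points. Then $|t-t'|\gg(\|t\|\,\|t'\|)^{-1/4}$. If $t\in M_\chi$ and $t'\in M_{\chi'}$, then $|t-t'|\gg(|\chi||\chi'|)^{-1}$. If both points lie in $M_\chi$, then $|t-t'|\gg|\chi|^{-1}$.
\end{lemma}

\begin{proof}
A finite subgroup of $T$ containing the images of $k$ linearly independent vectors of length $O(\rho)$ has order $\gg\rho^{-k}$. Apply this to the images of a shortest lift of $t-t'$ under a basis of $\fg\cap\End V$. By Lemma \ref{lem:monodromy}(4), we get the first claim. Next fix finitely many $\gamma\in\Gamma$ that span $\QQ[\Gamma]\subset\End V_\QQ$. By irreducibility, their translates of any non-zero rational vector or covector span the whole space. Hence $\#M_\chi\ll|\chi|^n$, and a finite $\Gamma$-stable group containing $t-t'$ has order $\gg|t-t'|^{-n}$. Apply this to $M_\chi+M_{\chi'}$ and to $M_\chi$.
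\end{proof}

\begin{lemma}\label{lem:growth}
Let $N_1,\dots,N_k$ be $\Gamma$-conjugates of $N$ forming a basis of $\fg$. Let $t\in T[m]$, and let $J\subset(\ZZ/m)^k$ have density at least $\theta$. For every $\eps>0$, the points
$$
(1+j_kN_k)\cdots(1+j_1N_1)\,t,\qquad j\in J,
$$
take $\gg m^{-\eps}\|t\|$ distinct values, where the constant depends on $\theta$, $\eps$ and the basis.
\end{lemma}

\begin{proof}
A lift of $t$ to $V_\QQ$ gives a polynomial map $\Phi:\QQ^k\to V_\QQ$ of degree at most $k$. Its partial derivatives at $0$ generate a subgroup of $T$ of order $M\gg\|t\|$. For each prime $p\mid m$, some minor $\Delta_p(j)$ of the Jacobian matrix (possibly the empty one) has $|\Delta_p(0)|_p$ equal to the $p$-part $M_p$ of $M$.

Fix the variables not involved in this minor. The $p$-adic change of variables formula and B\'ezout's bound for non-singular solutions give
$$
\int_{\{j\in\ZZ_p^k:\ \Phi(j)\in v+V\otimes\ZZ_p\}}|\Delta_p|_p\,dj\leq C\qquad(v\in V\otimes\QQ_p).
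$$
The usual sublevel estimate for polynomials of bounded degree gives $\int(|\Delta_p|_p/M_p)^{-\kappa}dj\leq C$. Here $C,\kappa>0$ depend only on $k$. View $J$ inside $\prod_{p\mid m}\ZZ_p^k$, and let $\omega(m)$ be the number of primes dividing $m$. If there are $R$ distinct values, H\"older's inequality yields
$$
R\,C^{\omega(m)}\geq\int_J\prod_{p\mid m}|\Delta_p|_p\,dj\geq\theta^{1+1/\kappa}C^{-\omega(m)/\kappa}M.\qedhere
$$
\end{proof}

\section{Conjugates of a small point near a degenerate fibre}\label{sec:cusp}

Let $L=\CC(C)$ have degree $D$ over $K$ and satisfy $(\mathrm R_\eps)$. Let $P\in A(L)$ be non-torsion and put $H=D\hh(P)$. We assume that $D$ is large in terms of $A$ and $\eps$, on which implied constants may depend. We write $X\lap Y$ for $X\ll D^{O(\eps)}Y$. Constants in exponents depend only on $g$. In particular, an integer of size $D^{O(1)}$ has $\lap1$ divisors.

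Locally the fibres are $\CC^g/(\tau\ZZ^g+\ZZ^g)$. A logarithm $z=\tau p+p'$ of $P$ has real Betti coordinates $(p,p')$. The form $\varpi=dz-d\tau\cdot p=\tau\,dp+dp'$ takes values in the Lie bundle and does not change when a flat section is added to $z$. The height is the integral of the Betti form \cite{CDMZ,GV}, so
\begin{equation}\label{eq:Betti}
H\asymp\int_C i\,{}^t\varpi\,(\im\tau)^{-1}\wedge\overline\varpi .
\end{equation}
We measure $|\varpi|$ with a smooth metric on the Lie bundle of the semiabelian model over $B$.

Near a point of $\Sigma$, write $q=e^{2\pi iw}$ and $y=\im w$. We can take
$$
\tau(w)=\begin{pmatrix}0&0\\0&Q\end{pmatrix}w+\tau^*(q),
$$
where $Q$ is a positive definite integral matrix and $\tau^*$ is holomorphic at $0$. Split vectors into two blocks accordingly. At the chosen point of $\Sigma$, we have $N(p,p')=(0,(0,Qp_2))$. When $\re w$ is bounded, we have $|p|+|p'|\ll|\tau p+p'|$.

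Put $y_1=D^\eps$. Take $w_0$ with $\im w_0=y_1+1$ and $|\re w_0|\leq1$ at the chosen point of $\Sigma$. Let $I$ be the fibre of $C$ over $w_0$, so that $\#I=D$. Let $\beta:I\to T$ be given by the Betti coordinates of $P$. Put $\iota=0$ if $r=g$, and $\iota=1$ otherwise.

\begin{proposition}\label{prop:cusp}
We have $\int_C|\varpi|^2\lap H$ and $\sum_{i\in I}\sup|\varpi/dw|^2\lap H$, where the supremum is over the disc $|w-w_0|\leq1/4$ around $i$.

Let $\{N_a\}_{a\in\cF}$ be a fixed finite set of $\Gamma$-conjugates of $N$. We can choose $w_0$ so that, for each $a\in\cF$, there are a permutation $u_a$ of $I$ and a map $x_a:I\to N_aT$ with the following properties. The map $x_a$ is constant on each cycle of $u_a$, its value has finite order dividing the length of that cycle, and for all $j\in\ZZ$,
\begin{equation}\label{eq:lines}
\sum_{i\in I}|x_a(i)-N_a\beta(i)|^2\lap H,\qquad
\sum_{i\in I}|\beta(u_a^ji)-\beta(i)-jx_a(i)|^2\lap |j|^\iota H .
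\end{equation}
\end{proposition}

\begin{proof}
By $(\mathrm R_\eps)$, the part of $C$ over $y\geq y_1$ is a union of discs, at every point of $\Sigma$. Consider one of them, with ramification index $m$. The torsion sections $\tau\cdot(0,p_2^\infty)$ with $mQp_2^\infty$ integral meet all components of the N\'eron model. Hence
$$
z=\tau p^\infty+p'^\infty+f,
$$
where $p^\infty,p'^\infty$ are real constants, $mQp_2^\infty$ is integral, and $f=(f_1,f_2)$ is holomorphic in $q^{1/m}$. Adjusting $p_1^\infty$ and $p'^\infty$, we arrange that $f_1$ and $\re f_2$ vanish at the centre.

Write $\im\tau^*(0)=\left(\begin{smallmatrix}T_1&T_2\\{}^tT_2&T_3\end{smallmatrix}\right)$ and put $F=f_2-{}^tT_2T_1^{-1}f_1$. Expand $f_1=\sum a_\lambda e^{i\lambda w}$ and $F=\sum b_\lambda e^{i\lambda w}$ over $\lambda\in\frac{2\pi}m\ZZ_{\geq0}$, and put
$$
\cN=m\sum_\lambda\big(\lambda|a_\lambda|^2+(1+\lambda)|b_\lambda|^2\big)e^{-2\lambda y_1}.
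$$
We claim that $\cN$ is $O(y_1^3)$ times the contribution of this disc to \eqref{eq:Betti}.

First replace $\tau^*(q)$ by $\tau^*(0)$. The second block of $(\im\tau)^{-1}\im f$ is then
$$
\tilde p_2=(yQ+T_3-{}^tT_2T_1^{-1}T_2)^{-1}\im F,
$$
and $\varpi=(f_1',\,f_2'-Q\tilde p_2)\,dw$. Since $dp=(\im\tau)^{-1}\im\varpi$, the density in \eqref{eq:Betti} is comparable to $|f_1'|^2+y|\nabla\tilde p_2|^2$. After diagonalizing the two real quadratic forms simultaneously, each coordinate of $\tilde p_2$ is a harmonic function divided by $y+\mathrm{const}$. Integrate the first term over $y\geq y_1$ and the second over $y_1\leq y\leq y_1+1$. Parseval's identity shows that the result is $\gg y_1^{-3}\cN$. It also gives $\int|\varpi|^2\ll\cN$ on the disc.

Restoring $\tau^*(q)$ changes $\varpi/dw$ and $\tilde p_2$ by $O(|q||f|)$. The integral of $|f|^2$ over a horizontal period is $O(m\cN)$, so the square integral of this error is $O(De^{-y_1}\cN)$, which is negligible. This proves the claim. Thus $\sum\cN\lap H$. Outside the discs, $|\varpi|^2$ is $O(y_1)$ times the density in \eqref{eq:Betti}. This proves the first estimate. The second follows from the mean value inequality for $f'$, $F$ and $f$.

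For $N$ itself, let $u$ be induced by $w\mapsto w+1$ and put $x=(0,(0,Qp_2^\infty))$. Then $mx=0$ and $x-N\beta=O(|F|+|q||f|)$. Moreover,
$$
z(w+j)-z(w)=j\,(0,Qp_2^\infty)+f(w+j)-f(w).
$$
Sum over the $m$ points above $w_0$ and use the mean value inequality. The function $F$ contributes $O(\cN)$. The function $f_1$ is absent if $r=g$, and otherwise contributes $O(|j|\cN)$ because $|e^{i\lambda j}-1|^2\ll\lambda|j|$. This proves \eqref{eq:lines} for $N$ and every $w_0$.

Now let $N_a=\gamma N\gamma^{-1}$. Represent $\gamma$ by a loop of length $O(y_1)$ made of finitely many arcs, the first and last being vertical through $w_0$, with consecutive arcs crossing transversally. Move each arc in a family of parallel arcs. By Fubini's theorem we can choose them, for all $a$ at once, so that they avoid the branch points and the sum over all sheets of $|\varpi|^2$ has line integral $\lap H$. Lifting the loop gives a permutation $\gamma_*$ of $I$. By Cauchy--Schwarz, $\sum_i|\beta(\gamma_*i)-\gamma\beta(i)|^2\lap H$. Take $u_a=\gamma_*u\gamma_*^{-1}$ and $x_a=\gamma\circ x\circ\gamma_*^{-1}$.
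\end{proof}

The next proposition is the only step in Sections \ref{sec:cusp} and \ref{sec:rigidity} that uses that $P$ is non-torsion.

\begin{proposition}\label{prop:repulsion}
For every $0<c<1/4$ there is $\sigma>0$ with the following property, for all sufficiently small $\eps$. Suppose that $H\leq D^\eps$, and let $\cT\subset T$ be a $\Gamma$-invariant set of torsion points that is $D^{-1/2+2c}$-separated. Then fewer than $D^{1-\sigma}$ indices $i\in I$ have $\beta(i)$ within $D^{-1/2+c}$ of $\cT$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:monodromy}(2), some $k$-th symmetric power of the Hodge bundle, twisted by a negatively curved line bundle, is generated by sections $s_\nu$. Put $|z|_*=(\sum|s_\nu(z)|^2)^{1/2k}$ on the Lie bundle. Then $|z|_*\asymp|z|$. For every local holomorphic section $z\not\equiv0$, the current $dd^c\log|z|_*$ dominates a fixed positive form on $B$. The same holds after pulling back to $C$.

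Let $\omega$ be an area form on $B\setminus\Sigma$ that is hyperbolic near $\Sigma$. Choose a smooth function $h:B\setminus\Sigma\to[0,\log2D]$ as follows. For a fixed large $y_0$, it is a concave function of $y$ on $y\geq y_0$, equals $\log y$ on $y_0\leq y\leq D$, and is constant on $y\geq2D$. Elsewhere it is independent of $D$.

The set $\cT$ defines a torsion multisection over $B\setminus\Sigma$. In every fibre, its logarithms are $\gg D^{-1/2+2c}$ apart. So at each point of $C$ outside $\Sigma$, there is at most one logarithm $z$ of a point of $P-\cT$ whose length is less than a small multiple of $D^{-1/2+2c}$. Where it exists, it is holomorphic, and it has isolated zeros because $P$ is non-torsion. Put $\varphi=\log|z|_*-\kappa h$, with a fixed small $\kappa\in(0,c/2]$. Then
$$
dd^c\varphi\gg\mathbf 1_{y\leq D}\,\omega,\qquad d\varphi\wedge d^c\varphi\ll\omega+e^{-2\varphi}|\varpi|^2,
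$$
where $y\leq D$ denotes the complement of the cusp regions $y>D$. The second estimate uses $dz=\varpi+d\tau(\im\tau)^{-1}\im z$, whose last term is $O(|z||dw|/y)$ near $\Sigma$.

Put $\rho_0=D^{-1/2+9c/8}$ and $\rho_1=D^{-1/2+5c/4}$. The set $e^\varphi\leq2\rho_1$ stays inside the domain of $z$. For $\alpha>0$, let $\Psi(t)$ vanish for $t\geq\log\rho_1$ and satisfy $\Psi'(t)=\max(e^t,\rho_0)^{-\alpha}-\rho_1^{-\alpha}$ for $t<\log\rho_1$. Extend $\Psi(\varphi)$ by zero, and write $\Xi=\max(e^\varphi,\rho_0)^{-\alpha}$. On $e^\varphi<\rho_1$ we have
$$
dd^c\Psi(\varphi)\geq C_1(\Xi-\rho_1^{-\alpha})\mathbf 1_{y\leq D}\,\omega-C_2\,\alpha\,\Xi\,(\omega+\rho_0^{-2}|\varpi|^2),
$$
with $C_1,C_2>0$ depending only on $A$ and $c$. The function $\Psi(\varphi)$ is bounded above and its $dd^c$ is bounded below by a finite measure. So it has non-negative mass at each point over $\Sigma$, and its total mass away from these points is at most zero. Take $\alpha=C_1/2C_2$. Since $\int_C\omega\ll D$ and $\int_{y>D}\omega\ll1$, integration gives
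$$
\int_{\{e^\varphi\leq\rho_0,\ y\leq D\}}\omega\ll D(\rho_0/\rho_1)^\alpha+1+\rho_0^{-2}\int_C|\varpi|^2\lap D^{1-\alpha c/8}+D^{1-2c}.
$$
By Proposition \ref{prop:cusp}, all but $\lap D^{1-2c}$ indices have $|\varpi/dw|\leq D^{-1/2+c}$ on their disc of radius $1/4$. If such an index has $\beta(i)$ within $D^{-1/2+c}$ of $\cT$, its disc lies in the domain of the integral on the left. The discs are disjoint and have area $\gg y_1^{-2}$. The proposition follows.
\end{proof}

\section{Rigidity of the set of conjugates}\label{sec:rigidity}

This section proves the following result, under the assumptions of Section \ref{sec:monodromy}.

\begin{theorem}\label{th:saving}
If $\eps>0$ is sufficiently small, $D$ is large and $L/K$ satisfies $(\mathrm R_\eps)$, then $D\hh(P)>D^\eps$ for every non-torsion $P\in A(L)$.
\end{theorem}

Suppose that $H\leq D^\eps$. We will choose constants $c_0,c_1,c_2,\eps>0$ in this order, each sufficiently small in terms of $A$ and the preceding ones. Every case will end in a contradiction to Proposition \ref{prop:repulsion}.

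\subsection{A uniform configuration}
Let $e_a(i)$ be the order of $x_a(i)$. Cut each cycle of $u_a$ into consecutive blocks of length $e_a$, which we call \emph{$a$-lines}. We index the points of an $a$-line by $\ZZ/e_a$. To \emph{prune} a subset of $I$ of density $\theta$ means to delete repeatedly its points on any line that it meets in proportion less than a small multiple of $\theta$. For a fixed number of types of lines, at least half of the subset survives.

Put $\TT^2=\RR^2/\ZZ^2$. Given $a\in\cF$, a homomorphism $\pi:V\to\ZZ^2$ and a number $e\geq1$, define
$$
y_b(i)=\pi x_b(i),\qquad v_b(i)=\pi N_bx_a(i),\qquad d_b(i)=\#\big(\langle y_b(i)\rangle\cap\langle v_b(i)\rangle\big).
$$
Let $\ell_b(i)$ be the minimum of $\sqrt e$ and the length of a shortest non-zero $\xi\in\ZZ^2$ that kills both $y_b(i)$ and $v_b(i)$. The absolute constant $C_0$ below is chosen in Lemma \ref{lem:energy}.

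\begin{lemma}\label{lem:configuration}
For a suitable $\cF$ depending only on $A$ and $\eps$, there are $a,a'\in\cF$ with $W_a\cap W_{a'}=0$, a map $\pi$ of rank two vanishing on $U_{aa'}$ and taken from a fixed finite set, a subset $\cB\subset\cF$ indexing a basis of $\fg$, numbers $e$, $d$ and $\ell\leq\sqrt e$, and a set $I_0\subset I$ with $\#I_0\gg D$, such that the following hold for $i\in I_0$ and $b\in\cB$.
\begin{enumerate}
\item The orders of $x_a(i)$, $x_{a'}(i)$, $x_b(i)$, $y_b(i)$, $v_b(i)$ lie in $[eD^{-2\eps},e]$. Moreover, $\ell_b(i)\in[\ell D^{-\eps},\ell]$ and $d_b(i)\in[dD^{-\eps},d]$.
\item The inequality $\gcd(e_a(i),e_b(i))\geq eD^{-C_0\eps}$ holds either for all $(i,b)$ or for none.
\item Let $k\in\cB\cup\{a,a'\}$. Every $k$-line meeting $I_0$ meets it in proportion $\gg1$. If $i$ and $u_k^ji$ are points of $I_0$ on the same $k$-line, then
\begin{equation}\label{eq:approx}
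x_k(i)=N_k\beta(i)+O(\delta),\qquad\beta(u_k^ji)=\beta(i)+jx_k(i)+O(s),
\end{equation}
where $\delta=D^{-1/2+C\eps}$ for an absolute constant $C$, and $s=\delta e^{\iota/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=\eps^5$. The $\Gamma$-orbit of $N$ is Zariski dense in the irreducible $G$-orbit. So we can choose $\cF$ such that a polynomial of degree at most $n$ that is non-zero on the orbit vanishes on a proportion at most $\theta$ of $\cF$. For each pair $(a,a')$, choose the same number of maps $\pi$ of rank two vanishing on $U_{aa'}$, so that each vector outside $U_{aa'}$ is killed by a proportion at most $\theta$ of them.

By irreducibility, any non-zero vector of $V$ is killed by $\pi$ for a proportion $O(\theta)$ of the triples $(a,a',\pi)$. By Lemma \ref{lem:monodromy}(3), any non-zero vector of $W_a$ is killed by $\pi N_b$ for a proportion $O(\theta)$ of the triples $(a',\pi,b)$.

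Now suppose that $f_1,\dots,f_k$ are homomorphisms on a lattice, and that each non-zero vector is killed by at most $\theta'k$ of them. Then any subfamily of more than $\theta'k$ maps has a finite common kernel on the torus. Looking at one prime at a time, we get $\prod_\nu(\ord x/\ord f_\nu x)\ll(\ord x)^{\theta'k}$ for all torsion points $x$.

Fix $i\in I$. It follows that, outside a proportion $O(\eps^4)$ of the tuples $(a,a',\pi,b)$, we have $W_a\cap W_{a'}=0$, $\ord y_b(i)\geq D^{-\eps}e_b(i)$ and $\ord v_b(i)\geq D^{-\eps}e_a(i)$. For a proportion $\gg\eps$ of $\cF$, the orders $e_k(i)$ lie in one interval $[eD^{-\eps},e]$, where $e$ is a power of $D^\eps$. Among these indices we can therefore fix $(a,a',\pi)$ for which a proportion $\gg\eps$ of the $b\in\cF$ are good. Pigeonholing $\ell_b$, $d_b$ and the inequality in (2) leaves a proportion $\gg\eps^3$, with an absolute constant. This exceeds $\theta$, so the remaining $N_b$ contain a basis of $\fg$. There are boundedly many possible choices, so the same one works for $\gg D$ indices $i$.

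Finally, sum the second estimate in \eqref{eq:lines} over $|j|\leq e$ and choose the best origin on each line of length in $[eD^{-\eps},e]$. The total square error on these lines is $\lap e^\iota$. Thus \eqref{eq:approx} holds after deleting $o(D)$ indices. Pruning completes the proof.
\end{proof}

The non-empty words in the $N_b$, $b\in\cB$, span a non-zero ideal of the simple algebra $\QQ[\Gamma]$. So there is a fixed integer $k_0\geq1$ such that $k_0\ZZ[\Gamma]$ lies in the $\ZZ$-span of the non-empty words of length at most $n^2$. In particular,
\begin{equation}\label{eq:unit}
k_0=\sum_{b\in\cB}A_bN_b,\qquad k_0\beta(i)=\sum_{b\in\cB}A_bx_b(i)+O(\delta)\quad(i\in I_0),
\end{equation}
with fixed $A_b\in\ZZ[\Gamma]$. We will also use that, among $\lceil2/\theta\rceil$ events of probability at least $\theta$, two occur together with probability at least $\theta^2/2$.

\begin{lemma}\label{lem:huge}
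We have $e\leq D^{1-c_0}$, and hence $s\leq D^{-c_0/3}$.
\end{lemma}

\begin{proof}
Otherwise each $x_b$ takes $\lap D^{c_0}$ values on $I_0$. So all $x_b$, $b\in\cB$, are constant on a subset $I_1$ of density $D^{-O(c_0)}$. For each $b$ there is $1\leq j_b\leq D^{O(c_0)}$ such that $I_1\cap u_b^{-j_b}I_1$ has density $D^{-O(c_0)}$. Apply $N_{b'}$ to \eqref{eq:lines} at a suitable point of this intersection. We get $|j_bN_{b'}x_b|\leq D^{-1/2+O(c_0)}$ on $I_1$ for all $b'\in\cB$. By \eqref{eq:unit}, the set $\beta(I_1)$ lies within $D^{-1/2+O(c_0)}$ of $T[m]$, where $m=k_0^2\prod j_b\leq D^{O(c_0)}$. For small $c_0$, this contradicts Proposition \ref{prop:repulsion} with $c=1/8$.
\end{proof}

For $Z\subset\TT^2$, let $|Z|$ be its measure and $Z^s$ its $s$-neighbourhood. We write $Z^+$ for a neighbourhood whose radius is a suitable constant multiple of $s$, so that $|Z^+|\ll|Z^s|$. Fix $X=\pi\beta(I_0)^+$ with a large constant, and put $e^*=\min(e,1/s)$.

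An $s$-ball contains $O(1+ms)$ points of a subgroup of order $m$ in a torus. Indeed, if the subgroup has a non-zero element of size $O(s)$, the multiples of that element give $\gg1/s$ disjoint translates of the ball. It follows that, for every $i\in I_0$, there are $\gap Ds^2e^*$ indices of $I_0$ whose image under $\pi\beta$ is within $O(s)$ of $\pi\beta(i)$. If $r=g$, use the $a$-line through $i$. If $r<g$, the $a'$-line through $i$ has $\gap e^*$ points of $I_0$ that are separated by a large multiple of $s$ modulo $N_aT$. Their $a$-lines are distinct and give $\gap ee^*$ indices. Therefore
\begin{equation}\label{eq:X}
\#\{i\in I_0:\pi\beta(i)\in Z^+\}\gap De^*|Z^s|\quad(Z\subset X),\qquad|X^s|\lap1/e^*.
\end{equation}

\subsection{Short characters}
We next show that a character which almost kills the points $x_b$ produces a whole invariant lattice of such characters.

\begin{lemma}\label{lem:propagation}
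There is $C_1$, depending only on $g$, with the following property. Let $\sigma\geq\eps$ and let $I_1\subset I_0$ have density at least $D^{-\sigma}$ in $I$. Suppose that $0\neq\chi_i\in V^\vee$ and $m_i\geq1$ are given for $i\in I_1$ and are constant along $b$-lines for all $b\in\cB$. Suppose also that
$$
\ord\chi_i(x_b(i))\leq m_i\quad(b\in\cB),\qquad m_i^3|\chi_i|s\leq D^{-C_1\sigma}.
$$
Then there is $b_0\in\cB$ such that, for at least $D^{1-C_1\sigma}$ indices $i\in I_1$, the point $\beta(i)$ is within $O(\delta)$ of $M_{\chi_i'}$, where $\chi_i'=k_i\chi_iN_{b_0}\neq0$ and $1\leq k_i\leq D^{C_1\sigma}m_i$.
\end{lemma}

\begin{proof}
Choose $b_0$ with $\chi_iN_{b_0}\neq0$ for a positive proportion of $I_1$, and let $o_i$ be the order of $\chi_i(x_{b_0}(i))$. We claim that, for any $b_1,\dots,b_k\in\cB$ with $k\leq n^2+1$, we can pass to a further subset of density $D^{-O(\sigma)}$ on which the order of
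$$
\chi_iN_{b_0}\cdots N_{b_{k-1}}(x_{b_k}(i))
$$
divides $o_i$ times an integer of size $D^{O(\sigma)}$.

We argue by induction on $k$. Suppose that the claim holds for an expression $\psi(x_b(i))$ on a pruned set of density $\theta=D^{-O(\sigma)}$. Consider a $b'$-line meeting this set, and let $t_j$ be the value of $\psi(x_b)$ at its $j$-th point, when that point is in the set. Then $\ord t_j\leq m=D^{O(\sigma)}m_i$. By \eqref{eq:approx},
$$
t_j=t_*+jt+O(s'),\qquad t=\psi N_b(x_{b'}),\quad s'=|\chi_i|s .
$$
Let $o$ be the order of $t$. A given value of $t_j$ occurs for a proportion $O(1/o+s')$ of the line, and there are at most $m^2$ values. Hence $o\ll m^2/\theta$ and $os'\leq1$.

The points $ot_j$ lie in an arc of length $O(os')$, so they take $O(1+os'm^2)$ values. Given $ot_j$, the order of $t_j$ divides $o\cdot\ord(ot_j)$ and so has $\lap1$ possibilities. Given also this order, there are at most $\gcd(o,\ord t_j)$ possibilities for $t_j$. Thus the proportion of the line on which $\gcd(o,\ord t_j)\leq o/R$ is
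$$
\lap(1+os'm^2)\,\frac{\min(o/R,\,m)}{o}\leq\frac1R+s'm^3 .
$$
This is $o(\theta)$ for a suitable $R=D^{O(\sigma)}$, provided $C_1$ is large. At the remaining points, $o$ divides $\ord t_j$ times an integer at most $R$. This proves the claim.

Apply the claim successively to all words. By the choice of $k_0$, we obtain $k_i'\leq D^{O(\sigma)}m_i$ such that all $x_b(i)$, $b\in\cB$, lie in $M_{k_i'\chi_iN_{b_0}}$. By \eqref{eq:unit}, we may take $k_i=k_0k_i'$.
\end{proof}

\begin{corollary}\label{cor:strip}
For every $0<c<1/2$ there is $\sigma>0$ such that the following holds for small $\eps$. If $0\neq\xi\in\ZZ^2$ satisfies $|\xi|s\leq D^{-c}$, and $Z\subset X$ lies in a coset of $\ker\xi$, then $|Z^s|<D^{-\sigma}/e^*$.
\end{corollary}

\begin{proof}
Suppose not, and put $\chi=\xi\pi$. By \eqref{eq:X}, the function $\chi\beta$ is constant up to $O(|\xi|s)$ on a pruned subset of density $\theta=D^{-O(\sigma)}$. On each $b$-line meeting this subset, a proportion $\gg\theta$ of the points $j\chi(x_b)$ lie in an arc of length $O(D^{-c})$. So $\chi(x_b)$ has order $O(1/\theta)$. Apply Lemma \ref{lem:propagation} and pigeonhole on $k_i$. We find $D^{1-O(\sigma)}$ indices with $\beta(i)$ within $O(\delta)$ of a single $M_{\chi'}$, where $|\chi'|\leq D^{O(\sigma)}|\xi|$. By Lemma \ref{lem:separation}, this group is $D^{-1/2+c/2}$-separated. For small $\sigma$, this contradicts Proposition \ref{prop:repulsion}.
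\end{proof}

\begin{lemma}\label{lem:large}
We have $es\leq D^{-c_1}$. In particular, $e^*=e$.
\end{lemma}

\begin{proof}
Otherwise $e^*\geq D^{-c_1}/s$. Take $i\in I_0$ and $b\in\cB$, and put $Y=\langle y_b(i)\rangle$. The set $Z=X\cap(\pi\beta(i)+Y)$ contains a positive proportion of this coset, so
$$
|Z^s|\gg|Y^s|\gap s^2e^*\geq D^{-2c_1}/e^* .
$$
Let $\xi$ be a shortest non-zero character killing $Y$. By transference, $Y$ is $O(1/|\xi|)$-dense. Hence $\min(1,|\xi|^2s^2)\ll|Y^s|\ll|X^s|\lap D^{c_1}s$. Lemma \ref{lem:huge} gives $|\xi|s\leq D^{-c_0/7}$. For small $c_1$, this contradicts Corollary \ref{cor:strip}.
\end{proof}

\subsection{Denominators}
We first exclude the case in which the orders $e_b$ essentially agree.

\begin{lemma}\label{lem:coherent}
We have $\gcd(e_a(i),e_b(i))<eD^{-C_0\eps}$ for all $i\in I_0$ and $b\in\cB$.
\end{lemma}

\begin{proof}
Otherwise the opposite inequality always holds, and $m(i)=k_0\lcm_{b\in\cB}e_b(i)\lap e$. By \eqref{eq:unit}, there is $t(i)\in T[m(i)]$ within $O(\delta)$ of $\beta(i)$. If $i$ and $u_b^ji$ are points of $I_0$ on one $b$-line, then $e_b(i)$ divides both $m(i)$ and $m(u_b^ji)$, so their least common multiple is $\lap e$. By Lemma \ref{lem:large}, the approximations \eqref{eq:approx} become equalities:
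$$
x_b(i)=N_bt(i),\qquad t(u_b^ji)=(1+jN_b)\,t(i).
$$
Start from $i$ and move along lines of each type in $\cB$ in turn. Lemma \ref{lem:growth} shows that $t(i')\in T[m(i)]$ for $\gap\|t(i)\|$ indices $i'\in I_0$. This group is $D^{-1/2+c_1/2}$-separated. For small $c_2$, Proposition \ref{prop:repulsion} therefore gives $\|t(i)\|\leq D^{1-c_2}$ for every $i\in I_0$. But the set of all torsion points with $\|t\|\leq D^{1-c_2}$ is invariant, and it is $\gg D^{-1/2+c_2/2}$-separated by Lemma \ref{lem:separation}. For small $\eps$, this contradicts Proposition \ref{prop:repulsion}.
\end{proof}

Fix $b\in\cB$ and an $a$-line $\fl$ meeting $I_0$. Let $J\subset\ZZ/e_a$ index $\fl\cap I_0$. Write $y_j$ for the value of $y_b$ at $j\in J$, and $v$ for the constant value of $v_b$. By \eqref{eq:approx}, there is $y_*\in\RR^2$ with
\begin{equation}\label{eq:progression}
y_j=y_*+jv+r_j,\qquad r_j\in\RR^2,\quad|r_j|\ll s .
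\end{equation}

\begin{lemma}\label{lem:count}
For any finite subgroup $Y\subset\TT^2$, the proportion of $j\in J$ with $Y\subset\langle y_j\rangle$ is
$$
\lap\frac{e^2s}{\ell\,\#Y}+\min\Big(\frac d{\#Y},\,D^{-C_0\eps}\Big),
$$
where the implied exponent does not depend on $C_0$.
\end{lemma}

\begin{proof}
For such $j$, put $q_j=\ord(y_j)/\#Y$, which is at most $R=e/\#Y$. By the divisor bound we may fix $f=\gcd(q_j,\ord v)$. Let $\Lambda\subset\RR^2$ be the preimage of $Y+\langle fv\rangle$, and put $k=[\Lambda:\ZZ^2]$. Since $q_jy_j\in Y$, the vectors
$$
(q_j,p_j)=\big(q_j,\ q_j(y_*+r_j)\big)
$$
lie in the lattice $f\ZZ\times\Lambda$, of covolume $f/k$. They also lie in the symmetric convex body $|q|\leq R$, $|p-qy_*|\ll Rs$. The congruence $q_jjv\equiv-p_j\pmod Y$ shows that each vector arises from a proportion $O(\#Y/k)$ of the $j$. If the lattice points of a symmetric convex body span the ambient space, their number is bounded by a constant times volume over covolume. We apply this inside the span of our vectors.

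If the span has dimension three, there are $O(R^3s^2k)$ vectors. The proportion is then $\ll e^3s^2/(\#Y)^2$. Since it is also at most $1$, it is $\ll e^{3/2}s/\#Y\leq e^2s/(\ell\,\#Y)$.

If the span is a plane, write it as $mq+\xi\cdot p=0$, with $(m,\xi)$ primitive in $f^{-1}\ZZ\times\Lambda^\vee$. Use $q$ and arc length at fixed $q$ as coordinates. The plane lattice has covolume $f|\xi|/k$, and the section of the body has area $O(R^2s)$. So the proportion is $\ll e^2s/(f|\xi|\,\#Y)$. The non-zero character $f\xi$ kills $v$, and it kills $y_j$ because $f\xi\cdot(y_*+r_j)=-fm\in\ZZ$. Hence $f|\xi|\gap\ell$.

If the span is a line, then $y_j=y'+jv$ for a fixed $y'$ of order at most $e^2$. Thus $\ord y_j$ divides $\ord y'\cdot\ord v$ and takes $\lap1$ values. There are then $\lap1$ vectors, and the proportion is
$$
\lap\frac{\#Y}k=\frac{f\cdot\#(Y\cap\langle fv\rangle)}{\ord v}\lap\frac d{\#Y},
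$$
since $f\leq R$. Moreover, a given order $o$ occurs for a proportion $\ll\gcd(o,\ord v)/\ord v$ of the $j$. This is $\lap D^{-C_0\eps}$ by Lemma \ref{lem:coherent}.
\end{proof}

Choose $z_\fl\in\pi\beta(\fl\cap I_0)$. Let $\nu_\fl$ be the average over $j\in J$ of the uniform measures on the cosets $z_\fl+\langle y_j\rangle$. Then $|\hat\nu_\fl(\xi)|$ is the proportion $\mu(\xi)$ of $j\in J$ with $\xi\cdot y_j=0$. By Lemma \ref{lem:configuration}(3), we have $\nu_\fl(X)\gg1$.

These measures control $\pi\beta$ in the following sense. Choose $i_0\in I_0$ uniformly, and then choose $i\in I_0$ uniformly on the $b$-line of $i_0$. Then $i$ is uniform in $I_0$, and
\begin{equation}\label{eq:mixture}
\begin{gathered}
\text{given the $a$-line $\fl$ of $i_0$, the point $\pi\beta(i)$ is within $O(s)$ of}\\
\text{a random point of $X$ whose law is $O(\nu_\fl)$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:energy}
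If $C_0$ is large enough, then $\ell\lap\min(e^2s,\,1/(es))$, $e\geq D^{1/6}$, and
\begin{equation}\label{eq:spread}
\nu_\fl(Z)^2\lap\frac{|Z^s|}{\ell s}\qquad\text{for all }Z\subset\TT^2 .
\end{equation}
\end{lemma}

\begin{proof}
Some subgroup of $\langle v\rangle$ of order $\gap d$ lies in $\langle y_j\rangle$ for a proportion $\gap1$ of the $j$. For large $C_0$, Lemma \ref{lem:count} then gives $d\lap e^2s/\ell$. Sum Lemma \ref{lem:count} over the subgroups of $\langle y_j\rangle$, weighted by their orders. For each $j$ we obtain
\begin{equation}\label{eq:overlap}
\frac1{\#J}\sum_{k\in J}\#\big(\langle y_j\rangle\cap\langle y_k\rangle\big)\lap\frac{e^2s}\ell .
\end{equation}
In particular, $1\leq\ell\lap e^2s\lap e^{5/2}D^{-1/2}$, so $e\geq D^{1/6}$.

Let $\Lambda_j\subset\ZZ^2$ be the annihilator of $y_j$, and let $\lambda_{jk}$ be the first minimum of $\Lambda_j\cap\Lambda_k$. The sum $E=\sum_{|\xi|\leq1/s}\mu(\xi)^2$ is the average number of points of $\Lambda_j\cap\Lambda_k$ in the disc of radius $1/s$. This number is
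$$
\ll1+\frac1{s\lambda_{jk}}+\frac1{s^2\,\#\langle y_j,y_k\rangle}.
$$
The first term is at most $1/(\ell s)$. By \eqref{eq:overlap}, the third is $\lap1/(\ell s)$ on average. The average of the second over $k$ is at most
$$
\frac1{s\sqrt e}+\sum_{\xi\in\Lambda_j,\ 0<|\xi|<\sqrt e}\frac{\mu(\xi)}{s|\xi|}.
$$
By \eqref{eq:progression}, we have $\mu(\xi)\ll1/\ord(\xi\cdot v)+|\xi|s$. Since $\Lambda_j$ has covolume $\gap e$, the vectors in this sum are multiples $m\xi_0$ of $\lap1$ primitive vectors $\xi_0$ of $\Lambda_j$. Put $o=\ord(\xi_0\cdot v)$, so that $o|\xi_0|\gap\ell$. The multiples of $\xi_0$ contribute
$$
\ll\sum_{m<\sqrt e}\Big(\frac{\gcd(m,o)}{s\,m\,o|\xi_0|}+1\Big)\lap\frac1{\ell s}+\sqrt e\ll\frac1{\ell s},
$$
because $es\leq1$. Thus $E\lap1/(\ell s)$.

Convolve $\nu_\fl$ with a non-negative kernel of Fej\'er type that is $\gg s^{-2}$ on the ball of radius $s$ and has bounded Fourier coefficients supported in $|\xi|\leq1/s$. Cauchy--Schwarz gives $\nu_\fl(Z)^2\ll E|Z^s|$, which is \eqref{eq:spread}. Taking $Z=X$ and using \eqref{eq:X}, we get $\ell s\lap1/e$.
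\end{proof}

\subsection{Proof of Theorem \ref{th:saving}}
We distinguish two cases according to the size of $\ell$.

\medskip
\noindent\emph{Case 1: $\ell\leq\sqrt e\,D^{-c_2}$.}
Two non-parallel characters of length at most $\ell$ cannot both kill a point of order $\gap e$. So the shortest character $\xi_b(i)$ killing $y_b(i)$ and $v_b(i)$ has a direction $\omega_b(i)$ that is determined by either point. We represent each direction by one primitive vector. Thus $\omega_b$ is constant along $a$-lines and along $b$-lines in $I_0$.

In fact, $\pm\xi_b$ is constant along an $a$-line $\fl$. To see this, let $\xi_0$ be the least multiple of $\omega_b$ that kills $v$. The points $\xi_0\cdot y_j$ have order at most $\ell/|\xi_0|$ and agree up to $O(|\xi_0|s)$. Since $\ell^2s\leq D^{-c_1}$, they are equal. Hence $\nu_\fl$ is supported on a coset of $\ker\xi_b$. The $s$-neighbourhood $S_\fl$ of this coset has measure $O(\ell s)$ and is the preimage of a subset of the circle under $\omega_b$.

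We claim that, for most $i\in I_0$, the direction $\omega_b(i)$ does not depend on $b$. For each direction $\omega$ with $|\omega|\leq\ell$, divide the circle into equal arcs of length $\asymp|\omega|s$, and call their preimages under $\omega$ bands. Put $\theta=D^{-C\eps}$ with $C$ large. Let $Y_\omega$ be the union of the bands in which $X^s$ has density at least $\theta$, and put $m=\sum_\omega|Y_\omega|$. Non-parallel characters are independent random variables on $\TT^2$, so
$$
\theta m\leq\int_{X^s}\sum_\omega\mathbf 1_{Y_\omega}\leq|X^s|^{1/2}(m+m^2)^{1/2}.
$$
Since $|X^s|\lap1/e\leq D^{-1/6}$, this gives $m\lap1/e$.

Fix $b$ and $\fl$, and let $\omega$ be the value of $\omega_b$ on $\fl$. The bands meeting $S_\fl$ have total measure $O(\ell s)$, and $S_\fl$ is independent of $Y_{\omega'}^+$ for $\omega'\neq\omega$. Hence
$$
|S_\fl\cap X^s\setminus Y_\omega|\ll\theta\ell s,\qquad\Big|S_\fl\cap\bigcup_{\omega'\neq\omega}Y_{\omega'}^+\Big|\ll m\ell s .
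$$
By \eqref{eq:mixture} and \eqref{eq:spread}, for all but $o(D)$ indices $i\in I_0$, the direction $\omega_b(i)$ is the unique $\omega$ with $\pi\beta(i)\in Y_\omega^+$. The sets $Y_\omega$ do not depend on $b$, which proves the claim.

Let $\omega(i)$ be the common direction. It is constant along $b$-lines for every $b\in\cB$. Put $\chi_i=\omega(i)\pi$ and $m_i=\ell/|\omega(i)|$. By Lemma \ref{lem:energy},
$$
m_i^3|\chi_i|s\ll\ell^3s\leq D^{-2c_2}\,\ell es\lap D^{-2c_2}.
$$
In particular, $\ell\leq s^{-1/3}\leq D^{1/6}$. Lemma \ref{lem:propagation} applies with $\sigma=\eps$. It shows that $\gap D$ indices have $\beta(i)$ within $O(\delta)$ of the union of the $M_\chi$ with $0<|\chi|\leq D^{1/5}$. By Lemma \ref{lem:separation}, this union is $\gg D^{-2/5}$-separated. This contradicts Proposition \ref{prop:repulsion}.

\medskip
\noindent\emph{Case 2: $\ell>\sqrt e\,D^{-c_2}$.}
In this case we allow $\lap$ to hide factors $D^{O(c_2)}$. Lemma \ref{lem:energy} gives $e^{3/2}s\gap1$, so $\ell s\gap1/e$, and \eqref{eq:spread} becomes
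\begin{equation}\label{eq:spread2}
\nu_\fl(Z)^2\lap e|Z^s| .
\end{equation}
Fix $b\in\cB$. Call a point of $I_0$, at position $j$ on its $b$-line, rich if the positions $j+k$ and $j+2k$ lie in $I_0$ for a proportion $\gg1$ of the $k\in\ZZ/e_b$. By the theorem of Roth and Varnavides \cite{Var59}, a set of positive density in $\ZZ/e_b$ contains $\gg e_b^2$ three-term progressions. So there are $\gg D$ rich points. Hence the set $I_1$ of points of $I_0$ whose $a$-line has a proportion $\gg1$ of rich points satisfies $\#I_1\gg D$. For such a line $\fl$, the set $Z=\{w\in X:2w-z_\fl\in X\}$ has $\nu_\fl(Z)\gg1$, and so $|Z^s|\gap1/e$.

By \eqref{eq:X}, there is a function $0\leq f\ll1$ with $f\geq1$ on $X^+$, with $\int f\lap1/e$, and with Fourier support in $|\xi|\leq1/s$. Put
$$
F(z)=\int_{\TT^2}f(w)f(2w-z)\,dw .
$$
We have just shown that $F\gap1/e$ on $\pi\beta(I_1)^+$. By \eqref{eq:mixture}, some $a$-line $\fl$ satisfies $\int F\,d\nu_\fl\gap1/e$. On the other hand, $|\hat F(\xi)|=|\hat f(\xi)||\hat f(2\xi)|$, so
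$$
\max_\xi|\hat F(\xi)|\lap e^{-2},\qquad\sum_\xi|\hat F(\xi)|\leq\int f^2\lap1/e .
$$
Consequently, for some $\theta\gap1$, there are $\gap e$ frequencies $|\xi|\leq1/s$ with $\mu(\xi)\geq\theta$. At least $2/\theta$ of them lie in a square of side $\lap1/(s\sqrt e)$. Two of these kill $y_j$ simultaneously for a proportion at least $\theta^2/2$ of the $j$. Their difference $\xi$ satisfies $|\xi|s\lap e^{-1/2}$, and hence $|\xi|s\leq D^{-1/13}$.

The set $Z=X\cap(z_\fl+\ker\xi)$ has $\nu_\fl(Z)\gg\theta^2$. By \eqref{eq:spread2}, we have $|Z^s|\geq D^{-O(c_2)}/e$. For small $c_2$, this contradicts Corollary \ref{cor:strip}. The proof of Theorem \ref{th:saving} is complete.\qed

\section{Elliptic factors and Lehmer's inequality}\label{sec:Lehmer}

The preceding argument needs $g\geq2$. For elliptic curves, the bound $c/D$ is asserted in the preprint \cite{Pac00} but is treated as open in \cite{Sil24}, so we prove what we need. We restrict Jacobi forms to torsion sections and apply the valence formula, as in Aoki \cite{Aok22} and Li--Wang \cite{LW25}. We cancel the contribution of the cusps by a Hecke operator, as in the proof of the Manin--Drinfeld theorem \cite{Dri73}.

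\begin{proposition}\label{prop:elliptic}
Let $E$ be a non-isotrivial elliptic curve over the function field $L$ of a complex curve, and let $P\in E(L)$ be non-torsion. Let $H$ be its canonical height relative to $L$ and the divisor $(O)$. Then $H\geq7/4800$.
\end{proposition}

\begin{proof}
Put $m=[L:\CC(j)]$. The point $P$ gives conjugate pairs $\pm P_1,\dots,\pm P_m$ on the elliptic curve with invariant $j$, each of height $H/m$ relative to $\CC(j)$. The polynomial $\prod_\nu(\wp(z)-\wp(P_\nu))$ in $\wp(z)$ has meromorphic modular forms as coefficients. Multiply it by a meromorphic modular form, so that the coefficients become holomorphic on $\HH$ without common zero. Then multiply by $(\vartheta^2/\eta^6)^m$, where $\vartheta$ is the odd theta function. We obtain a weakly holomorphic Jacobi form $\varphi=\sum c(n,l)q^n\zeta^l$ of index $m$ and some weight $k$, whose divisor consists exactly of the points $\pm P_\nu$.

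Following \cite{GSZ19}, put $\ord(\varphi,x)=\min\{n+lx+mx^2:c(n,l)\neq0\}$. At each place of $\CC(j)$, minus the logarithm of the canonical norm of $\varphi\eta^{-2k}$ is a N\'eron function for this divisor. It differs by a constant from the sum of the corresponding translates of the standard local height. At finite places the constant is zero, because $\varphi$ has no vertical zeros. At infinity it is $\int_0^1\ord(\varphi,x)\,dx-k/12$, because the standard local height has mean zero on the skeleton. Summing over all places at a torsion point gives
\begin{equation}\label{eq:mean}
\frac k{12}-\int_0^1\ord(\varphi,x)\,dx=2H .
\end{equation}

Consider
$$
\Phi_1=\varphi(2\tau,2z)\,\varphi\Big(\frac\tau2,z\Big)\,\varphi\Big(\frac{\tau+1}2,z\Big),\qquad\Phi_2=\varphi(\tau,z)^2\varphi(\tau,2z).
$$
Both are Jacobi forms of weight $3k$ and index $6m$, and both have order function $2\ord(\varphi,x)+\ord(\varphi,2x)$. Restrict them to the section of order $M$ over $X_1(M)$, where $M$ is a large prime. The order in $q$ at the cusp attached to $z=x\tau+y$ is then $\ord(\Phi_\nu,x)$. Indeed, cancellation is possible only at the finitely many corners of the order function, and at $x=0$ only for finitely many $y$.

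Thus $\Phi_1/\Phi_2$ restricts to a function on $X_1(M)$ with no zero or pole at the cusps. Let $\mu_M$ be the degree of $X_1(M)\to X(1)$. By the valence formula for $\Phi_2$ and by \eqref{eq:mean}, this function has degree at most $(6H+o(1))\mu_M$. Abramovich \cite{Abr96} proved that the gonality of $X_1(M)$ is at least $7\mu_M/800$. If $H<7/4800$, the function is therefore constant for all large primes $M$. By continuity,
\begin{equation}\label{eq:flat}
\Phi_1(\tau,x\tau+y)\,\Phi_2(\tau',x\tau'+y)=\Phi_2(\tau,x\tau+y)\,\Phi_1(\tau',x\tau'+y)
\end{equation}
for all real $x,y$ and all $\tau,\tau'\in\HH$.

The zeros of $\Phi_1$ are preimages of zeros of $\varphi$ under $2$-isogenies, so they have height $H/2m$. Since $H>0$, the form $\Phi_1$ does not vanish identically along $P_1$, whereas $\Phi_2$ does. By \eqref{eq:Betti}, the Betti coordinates $(x,y)$ of the points of $P_1$ where $\Phi_1\neq0$ cover a non-empty open set. Then \eqref{eq:flat} gives $\Phi_2=0$, a contradiction.
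\end{proof}

\begin{proof}[Proof of Theorems \ref{MTH1} and \ref{MTH2} and Corollary \ref{COR}]
Choose a finite extension $K'/K$ over which $A$ is isogenous to a product of geometrically simple, principally polarized, semistable abelian varieties $A_\nu$ with connected algebraic monodromy groups. Isogenies and changes of polarization alter the height by bounded factors. The degree $D'=[LK':K']$ lies between $D/[K':K]$ and $D$. If $D$ is large and $L/K$ satisfies $(\mathrm R_{\eps/2})$, then $LK'/K'$ satisfies $(\mathrm R_\eps)$ for each $A_\nu$.

Suppose that $\hh(P)>0$. Then some component $P_\nu$ of $P$ has positive height. If $A_\nu$ has good reduction everywhere, the height of $P_\nu$ relative to $LK'$ is the degree of a line bundle, so it is at least $1$. If $A_\nu$ is an elliptic curve with a place of bad reduction, this height is bounded below by Proposition \ref{prop:elliptic}. In the remaining case it exceeds $D'^{\eps}$ for large $D$, by Theorem \ref{th:saving}.

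For bounded $D$, the component groups of the N\'eron models over $LK'$ have bounded order. So the heights have bounded denominators, whatever the ramification. This proves Theorem \ref{MTH1}. Under the hypothesis of Theorem \ref{MTH2}, only the last of the three cases occurs, and non-torsion points have positive height by the Lang--N\'eron theorem. Finally, every subextension of $K_S/K$ of large degree satisfies $(\mathrm R_\eps)$, which gives the corollary.
\end{proof}

\begin{remark}
The same argument proves Corollary \ref{COR} for any set $S\subset B$, finite or not, that has no accumulation point in $\Sigma$ for the complex topology.
\end{remark}

\begin{remark}\label{rem:limit}
Condition $(\mathrm R_\eps)$ enters only through Proposition \ref{prop:cusp}. Branch points very close to $\Sigma$ can join discs with slightly different values of $x_a$. The error after $j$ steps along a line may then grow linearly in $j$, which is too much for Section \ref{sec:rigidity}. By Theorem \ref{MTH1}, any sequence of counterexamples to \eqref{eq:Lehmer} must have branch points outside $\Sigma$ within $\exp(-D^\eps)$ of $\Sigma$.
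\end{remark}

\end{document}
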